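\documentclass[a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Pro}[Def]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Ruled surfaces and irrational global Seshadri constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The global Seshadri constant of an ample line bundle $L$ on a surface is
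the infimum of its Seshadri constants over all points. We consider a very
general ruled surface over a curve of genus at least $12$, with fibre $F$,
and show that the Seshadri constant of every ample $L$ equals
$\min(L\cdot F,\sqrt{L^2})$ at every point. It follows that global
Seshadri constants can be irrational; in fact $\sqrt d$ occurs for each
integer $d\ge 3$.
\end{abstract}

\section*{Introduction}

J.-P. Demailly attached in \cite{Dem92} to an ample line bundle $L$ on a
smooth complex projective surface $X$ the \emph{Seshadri constants}
$$
\eps(L,x)=\inf_{D\ni x}\frac{L\cdot D}{\mult_x D},
\qquad
\eps(L)=\inf_{x\in X}\eps(L,x),
$$
where $D$ runs over the irreducible curves through $x$. The second number
is called the \emph{global} Seshadri constant. Both are at most
$\sqrt{L^2}$, and they are rational whenever they are smaller (see
\cite{Primer}, \cite{FHHSS}). Whether they are always rational has been a
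basic question of the theory.

For $\eps(L,x)$ the answer is now known to be negative. The first example
is due to A. Laface and L. Ugaglia \cite{LU26}, and an infinite series was
given in \cite{MMSZ26}. After the proof of Nagata's conjecture
\cite{OAI26a} (see also \cite{Tev26}), S. Rollenske \cite{Rol26} found
examples of Picard number one. In these results the point $x$ is very
general. Since Seshadri constants drop at special points, they do not
decide the global question, for which one needs $\eps(L,x)=\sqrt{L^2}$ at
\emph{all} points, with $L^2$ not a square. The global question is the
subject of the paper \cite{FHHSS} by {\L}. Farnik, K. Hanumanthu,
J. Huizenga, D. Schmitz and T. Szemberg, who obtain irrational values of
$\eps(L)$ on blow-ups of the plane assuming a strengthening of the SHGH
conjecture. Under the same assumption C. J. Jacob \cite{Jac26} finds an
open set of classes whose Seshadri constant is maximal at every point. To
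our knowledge no unconditional example has been given.

Here we settle the global question using ruled surfaces. Let $C$ be a
curve of genus $g\ge12$ and $V$ a vector bundle of rank two on $C$, of any
given degree, the pair $(C,V)$ being very general. We prove that on
$X=\PP(V)$, with fibre $F$,
$$
\eps(L,x)=\min\bigl(L\cdot F,\sqrt{L^2}\bigr)
\quad\text{for every ample $L$ and every }x\in X .
$$
In particular, $\sqrt d$ is the global Seshadri constant of a polarized
surface of degree $d$ for every $d\ge3$. The Seshadri constants of
rational and elliptic ruled surfaces were computed by L. Fuentes
Garc\'{\i}a \cite{Fue06}, and behave quite differently.

Section \ref{pre} introduces a family of linear inequalities on the
divisors of $X$, which implies the formula at a point $x$; points
satisfying them are called \emph{good}. In section \ref{tails} we let $C$
degenerate to a curve with tails, keeping $V$ trivial on the remaining
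part, and show that the inequalities at a point which specializes to that
part follow from the inequalities at the nodes (Proposition \ref{move}).
The argument is in the spirit of limit linear series \cite{EH86} and of
their specialization to graphs \cite{Bak08}. We then produce good points in
three steps. Section \ref{two} deals with very general points in genus $2$
(Proposition \ref{genus2}). It adapts the idea behind \cite{OAI26a} and
\cite{OAI26b}, of confining exponents to a triangle whose apex can be moved
at will; see \cite{Ito26} for an account, and \cite{Bru26} for a version
using semistable models. In section \ref{four} we obtain whole fibres of
good points in genus $4$ (Proposition \ref{genus4}). Finally, in section
\ref{all} we observe that the remaining bad points would determine an
effective divisor on the universal curve over the stack of pairs $(C,V)$.
Computing its degree on curves with tails, much as in \cite{EH87}, we reach
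a contradiction. This gives Proposition \ref{main}, and the results stated
above are Corollaries \ref{formula} and \ref{irrational}.

\section{Preliminaries}
\label{pre}

We work over $\C$, and \emph{very general} means outside countably many
proper closed subsets. The notions below make sense over any algebraically
closed extension of $\C$, and will also be used over the algebraic closure
$\bar K$ of $K=\C((t))$.

Let $V$ be a vector bundle of rank two on a smooth projective curve $C$,
and let $X=\PP(V)$ be the surface of lines in $V$. Denote by $F$ the class
of a fibre, by $F_x$ the fibre through $x\in X$, and put
$\xi=-\frac12K_{X/C}$. Then $\xi^2=F^2=0$ and $\xi\cdot F=1$. For a divisor
$D$ we set
$$
n(D)=D\cdot F,\qquad \beta(D)=D\cdot\xi,
$$
so that $D^2=2n(D)\beta(D)$. If $D$ is the divisor of a rational section
of $A\otimes\Sym^nV^\vee$, with $A$ a line bundle on $C$, then $n(D)=n$ and
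\begin{equation}
\label{beta}
\beta(D)=\deg A-\frac n2\deg V .
\end{equation}

Choose local coordinates $z,y$ at $x$, with $z$ pulled back from $C$. For
$0\le\theta\le1$ let $\nu_{x,\theta}$ be the valuation
$$
\nu_{x,\theta}\Bigl(\sum a_{ij}z^iy^j\Bigr)
=\min\{\,i+\theta j \mid a_{ij}\ne0\,\}.
$$
The ideal of elements with value at least $a$ is the sum of the ideals
$I^i\mathfrak m^j$ with $i+\theta j\ge a$, where $I$ and $\mathfrak m$ are
the ideals of $F_x$ and $x$. So $\nu_{x,\theta}$ does not depend on the
coordinates. Note that $\nu_{x,0}$ is the order along $F_x$ and
$\nu_{x,1}$ is the multiplicity at $x$. If $D$ is effective and does not
contain $F_x$, then
\begin{equation}
\label{trivial}
\nu_{x,\theta}(D)\le\theta\, n(D).
\end{equation}
For $\theta,\sigma\in[0,1]$ we define the \emph{defect} of $D$ at $x$ as
$$
\delta_x(D;\theta,\sigma)=
\sigma\,\nu_{x,\theta}(D)+(1-\sigma)\,\nu_{x,0}(D)
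-\beta(D)-\frac{\theta\sigma^2}{2}\,n(D).
$$
It is additive in $D$, continuous in $(\theta,\sigma)$, and zero for
$D=F_x$.

\begin{Def}
A point $x\in X$ is \emph{good} if $\delta_x(D;\theta,\sigma)\le0$ for all
effective divisors $D$ and all $\theta,\sigma\in[0,1]$. Otherwise it is
\emph{bad}. A point $c\in C$ is \emph{good for $V$} if all points of the
fibre over $c$ are good.
\end{Def}

Taking $\sigma=0$ one sees that $\xi$ is nef as soon as $X$ has a good
point. In that case $a\xi+bF$ is ample if and only if $a,b>0$.

\begin{Lem}
\label{seshadri}
If $x$ is good and $L$ is ample, then
$\eps(L,x)=\min(L\cdot F,\sqrt{L^2})$.
\end{Lem}
\begin{proof}
Write $L\equiv a\xi+bF$ and put $\sigma=\min(1,\sqrt{2b/a})$. The claimed
value is $a\sigma$, and it is an upper bound for $\eps(L,x)$. We have
$L\cdot F_x=a\ge a\sigma$. For any other irreducible curve $D$ the
inequality $\delta_x(D;1,\sigma)\le0$ gives
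$$
a\sigma\mult_xD\le a\beta(D)+\frac{a\sigma^2}2n(D)
\le a\beta(D)+b\,n(D)=L\cdot D . \qedhere
$$
\end{proof}

By a \emph{type} we mean a quadruple $\tau=(n,\beta,\theta,\sigma)$, where
$n$ and $2\beta$ are integers and $\theta,\sigma$ are rational numbers in
$(0,1)$. We call $x$ \emph{$\tau$-bad} if $\delta_x(D;\theta,\sigma)>0$ for
some effective $D$ with $n(D)=n$ and $\beta(D)=\beta$. There are countably
many types, and by continuity every bad point is $\tau$-bad for one of
them. For a fixed type the possible defects lie in a discrete subgroup of
$\mathbb Q$.

\begin{Lem}
\label{closed}
In a family of ruled surfaces over smooth curves, the $\tau$-bad points
form a closed subset of the total space. Its formation commutes with base
change.
\end{Lem}
\begin{proof}
The effective divisors with given $n$ and $\beta$ on the members of the
family are parametrized by a scheme which is proper over the base. The
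valuation ideals of $\nu_{x,\theta}$ and $\nu_{x,0}$ vary in flat families
with $x$, so $\nu_{x,\theta}(D)$ and $\nu_{x,0}(D)$ are upper
semicontinuous functions of $(x,D)$. Hence the pairs with positive defect
form a closed set, and so does its projection.
\end{proof}

The next lemma is a form of the semistability of parabolic bundles
\cite{MS80}. We include a direct proof.

\begin{Lem}
\label{parabolic}
Assume that all sections $S$ of $X$ have $S^2\ge0$, and that those through
$x$ have $S^2\ge1$. If $D$ is effective up to a multiple of $F_x$, then
$$
\nu_{x,\theta}(D)\le\beta(D)+\frac\theta2\,n(D)
\qquad\text{for all }\theta\in[0,1].
$$
\end{Lem}
\begin{proof}
Both sides are additive and they agree on $F_x$, so we may take $D$ to be
an irreducible curve. The case of a fibre is clear. A section has
$2\beta(D)=D^2$, and its value is $\theta$ or $0$ according to whether it
contains $x$ or not, so the claim follows from the hypotheses.

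Let now $n=n(D)\ge2$. By \eqref{beta}, the discriminant of the equation of
$D$ is a nonzero section of a line bundle of degree $2(n-1)\beta(D)$ on
$C$. Choose the fibre coordinate $y$ so that $x$ is $y=0$ and the point
$y=\infty$ of $F_x$ is not on $D$. Then $D$ has equation
$\prod_{k=1}^n(y-y_k(z))$, where the $y_k$ are Puiseux series of
nonnegative order. Putting $a_k=\min(\ord y_k,\theta)$ we have
$\nu_{x,\theta}(D)=\sum a_k$ and
$\ord(y_k-y_l)\ge\min(a_k,a_l)\ge a_k+a_l-\theta$. Therefore
$$
2(n-1)\beta(D)\ge\sum_{k\ne l}\ord(y_k-y_l)
\ge2(n-1)\nu_{x,\theta}(D)-n(n-1)\theta . \qedhere
$$
\end{proof}

We shall construct ruled surfaces by \emph{elementary transformations}.
Given points $q_1,\dots,q_r$ of $C\times\PP^1$ over distinct points $c_i$
of $C$, let $V\subset\OO_C^2$ be the subsheaf of sections whose value at
each $c_i$ lies on the line $q_i$. It has degree $-r$, and $\PP(V)$
coincides with $C\times\PP^1$ away from the fibres over the $c_i$. The
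effective divisors $D$ on $\PP(V)$ with $n(D)=n$ correspond to the nonzero
polynomials
$$
f=\sum_{j=0}^nf_jy^j,\qquad f_j\in H^0(C,A),
$$
whose divisor on $C\times\PP^1$ has multiplicity at least $n$ at every
$q_i$. Under this correspondence
\begin{equation}
\label{elm}
\beta(D)=\deg A-\frac{rn}2 .
\end{equation}

A \emph{degeneration} is a flat projective family of curves
$\cC\to\Spec\C[[t]]$ with smooth generic fibre $\cC_K$, whose special fibre
is a nodal curve of compact type. A node has \emph{thickness} $\ell$ if
$\cC$ has local equation $zz'=t^\ell$ there. The minimal resolution
replaces it by a chain of $\ell-1$ rational curves, and adjoining an $r$-th
root of $t$ multiplies all thicknesses by $r$. Degenerations will arise
from \emph{arcs}, that is, from morphisms with source $\Spec\C[[t]]$. Recall
that every closed point of an irreducible variety is the special point of
an arc whose generic point lies in a prescribed dense open set.

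Assume that $\cC$ is regular, so that line bundles on $\cC_K$ extend to
$\cC$. Denote by $C_v$ the components of the special fibre and by $\ord_v$
the order along $C_v$, and write $w\sim v$ if $C_w$ and $C_v$ meet at a
node. For a real function $\varphi$ on the set of components put
$$
\Delta\varphi(v)=\sum_{w\sim v}(\varphi_w-\varphi_v),
\qquad\text{so that}\qquad \sum_v\Delta\varphi(v)=0 .
$$
Let $U\subset\cC$ be open, let $A$ be a line bundle on $\cC$, and let
$f_0,\dots,f_n$ be rational sections of $A$, not all zero, which are
regular on $U\cap\cC_K$. Given a real function $h$ on the set of
components, define
\begin{equation}
\label{phi}
\varphi_v=\min_j\,(\ord_vf_j+jh_v).
\end{equation}
We say that $j$ is \emph{active} at $v$ if it attains this minimum. In that
case $\bar f_j$ denotes the restriction of $t^{-\ord_vf_j}f_j$ to $C_v$,
which is a nonzero rational section of $A|_{C_v}$.

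\begin{Lem}
\label{orders}
Let $j$ be active at $v$. On $C_v\cap U$ the section $\bar f_j$ is regular
away from the nodes, and its order at the specialization of a $K$-point $c$
is at least $\ord_cf_j$. At a node $C_v\cap C_w$ lying in $U$ its order is
at least
$$
\varphi_w-\varphi_v+j(h_v-h_w).
$$
\end{Lem}
\begin{proof}
On $U$, the divisor of $t^{-\ord_vf_j}f_j$ is the sum of an effective
horizontal divisor and $\sum_w(\ord_wf_j-\ord_vf_j)\,C_w$. Restrict it to
$C_v$, and use that $\ord_wf_j\ge\varphi_w-jh_w$ and
$\ord_vf_j=\varphi_v-jh_v$.
\end{proof}

\section{Moving a point to the tails}
\label{tails}

In this section we compare the defects on the generic fibre of a
degeneration with those on the special fibre. Let $\cC$ be a degeneration
and $V$ a vector bundle of rank two on $\cC$. Fix components
$T_1,\dots,T_k$ of the special fibre, $k\ge1$, each of which meets the rest
of the curve at a single point $p_i$. We call them \emph{tails}, and denote
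by $M$ the union of the points $p_i$ and the other components. The case of
two tails meeting each other, in which $M$ is a point, is allowed.

Assume that $V$ is trivialized on a Zariski open set $U\supset M$. Then
$\PP(V)$ is identified with $U\times\PP^1$ over $U$. Put
$X_i=\PP(V|_{T_i})$.

\begin{Pro}
\label{move}
Let $x$ be a $\bar K$-point of $\PP(V)$ specializing to
$(m,y_0)\in M\times\PP^1$, and put $x_i=(p_i,y_0)\in X_i$. Let $D$ be an
effective divisor on the geometric generic fibre of $\PP(V)$. Then there
are effective divisors $D_i$ on $X_i$ with $n(D_i)=n(D)$, and numbers
$\lambda_i\ge0$ with $\sum\lambda_i=1$, such that
$$
\delta_x(D;\theta,\sigma)\le
\sum_{i=1}^k\delta_{x_i}(D_i;\lambda_i\theta,\sigma)
\qquad\text{for all }\theta,\sigma\in[0,1].
$$
In particular, if all the $x_i$ are good then $x$ is good.

If $M$ is an irreducible curve and $m$ is not a node, then the $\lambda_i$
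are inversely proportional to the thicknesses of the nodes $p_i$.
\end{Pro}
\begin{proof}
Adjoin a root of $t$ so that $x$ and $D$ are defined over $K$, and replace
$\cC$ by its minimal resolution and $U$ by its preimage. All nodes, and all
components other than the tails, are contained in $U$. The image $c$ of $x$
in $\cC$ specializes to a smooth point of the special fibre lying over $m$.
So the component $C_0$ containing this point is not a tail. Changing the
trivialization by an element of $\mathrm{GL}_2(\C[[t]])$, we may assume
that $x$ has fibre coordinate $y=0$.

The divisor $D$ is given by a section $f$ of $A\otimes\Sym^nV^\vee$ on
$\cC_K$, where $A$ is a line bundle on $\cC$. On $U$ we write
$f=\sum f_jy^j$. Then
\begin{equation}
\label{atx}
\ord_cf_j\ge\nu_{x,\theta}(D)-\theta j\qquad\text{for all }j.
\end{equation}

Let $\gamma$ be the function on the components which vanishes on the tails
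and satisfies $\Delta\gamma(0)=-1$, and $\Delta\gamma(v)=0$ at every other
component which is not a tail. It exists and is nonnegative by the maximum
principle on the dual graph. Let $\lambda_i$ be its value on the component
adjacent to $T_i$. This is the value of $\Delta\gamma$ at $T_i$, so
$\sum\lambda_i=1$. In the situation of the last assertion, $C_0=M$ and
$\gamma$ is linear along the chains joining $M$ to the tails, which gives
the stated proportions.

Fix $\theta$, and define $\varphi$ by \eqref{phi} with $h=\theta\gamma$.
Let $C_v$ be a component which is not a tail, and choose $j$ active at $v$.
By Lemma \ref{orders}, the orders of $\bar f_j$ at the nodes add up to at
least $\Delta\varphi(v)-j\theta\Delta\gamma(v)$. Using \eqref{atx} when
$v=0$, we obtain
\begin{equation}
\label{middle}
\deg A|_{C_v}\ge\Delta\varphi(v)\quad(v\ne0),\qquad
\deg A|_{C_0}\ge\Delta\varphi(0)+\nu_{x,\theta}(D).
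\end{equation}

If $C_v=T_i$, then $\varphi_v$ is the order of $f$ along $T_i$. The
restriction of $t^{-\varphi_v}f$ to $T_i$ is a nonzero rational section of
$(A\otimes\Sym^nV^\vee)|_{T_i}$, with no poles except possibly at $p_i$.
Let $D_i'$ be its divisor on $X_i$; it does not depend on $\theta$. Near
$p_i$ its equation is $\sum\bar f_jy^j$, the sum being over the active $j$.
By Lemma \ref{orders} each $\bar f_j$ has order at least
$\Delta\varphi(v)-j\lambda_i\theta$ at $p_i$, and so
\begin{equation}
\label{tail}
\nu_{x_i,\lambda_i\theta}(D_i')\ge\Delta\varphi(v).
\end{equation}

Since $V$ has degree zero on the components which are not tails,
\eqref{beta} shows that $\beta(D)-\sum\beta(D_i')$ is the sum of the
degrees of $A$ on these components. Adding up \eqref{middle} and
\eqref{tail}, the terms $\Delta\varphi(v)$ cancel and we get
$$
\nu_{x,\theta}(D)-\beta(D)\le
\sum_i\bigl(\nu_{x_i,\lambda_i\theta}(D_i')-\beta(D_i')\bigr).
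$$
Take $\sigma$ times this inequality plus $1-\sigma$ times its case
$\theta=0$, and subtract
$\theta\sigma^2n/2=\sum\lambda_i\theta\sigma^2n/2$ from both sides. The
result is the claimed inequality for the $D_i'$. Adding a multiple of
$F_{x_i}$ makes $D_i'$ effective and changes neither $n$ nor the defects.
\end{proof}

The families to which we shall apply Proposition \ref{move} are provided by
the following lemma.

\begin{Lem}
\label{family}
Let $C_0$ be obtained by attaching smooth tails $T_1,\dots,T_k$ to a smooth
connected curve $M$ at distinct points $p_i$. Let $V_0$ be a vector bundle
of rank two on $C_0$, trivial on $M$. Then there are a smooth variety $B$,
with local coordinates $t_1,\dots,t_k$ at a point $0$, and a family of
nodal curves $\cC_B\to B$ with a vector bundle $V$, such that:
\begin{enumerate}
\item The fibre over $0$ is $(C_0,V_0)$, and $\cC_B$ has local equation
$zz'=t_i$ at $p_i$.
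\item $V$ is trivial on a Zariski neighbourhood of $M$.
\end{enumerate}
Moreover, the family may be chosen with a section through a given smooth
point of $C_0$.
\end{Lem}
\begin{proof}
The family of curves is a slice of a versal deformation of $C_0$, and after
an \'etale base change any finite set of smooth points extends to sections.
Let $R$ be a divisor supported on $C_0\setminus M$, of large degree on each
tail, so that $V_0^\vee(R)$ is globally generated. Two general sections
give an inclusion $V_0(-R)\to\OO^2$ which is an isomorphism along $M$. By
Bertini's theorem its determinant has only simple zeros. Thus $V_0(-R)$ is
obtained from $\OO^2$ by elementary transformations over points of
$C_0\setminus M$. Extend these points, and those of $R$, to sections, and
perform the same transformations and the same twist along them.
\end{proof}

\section{Very general points in genus two}
\label{two}

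Our first task is to show that good points exist. The stack of pairs
$(C,V)$ of given genus and degree is irreducible, and hence so is the stack
of triples $(C,V,x)$ with $x\in\PP(V)$.

\begin{Pro}
\label{genus2}
Let $e$ be an integer. If $(C,V,x)$ is a very general triple with $C$ of
genus $2$ and $\deg V=e$, then $x$ is good.
\end{Pro}

The proof rests on an estimate for Laurent polynomials, which is a variant
of the compressions used in \cite{OAI26a} and \cite{OAI26b}. We regard $z$
as a coordinate on the base and $Y$ as a coordinate on the fibre.

\begin{Lem}
\label{triangle}
Let $0<\theta,\sigma<1$, and let $\alpha,b$ be real numbers. Let
$G\in\C[z,z^{-1},Y]$ be nonzero, and assume that all its monomials $z^iY^j$
satisfy
$$
\theta\sigma j\le i-\alpha\le b+\theta\sigma(1-\sigma)j .
$$
Then $\nu_{(1,1),\theta}(G)\le b/\sigma$.
\end{Lem}
\begin{proof}
Write $G=(Y-1)^mG_1$ with $G_1(z,1)\ne0$. Suppose that the coefficient of
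$z^i$ in $G$ is nonzero, and put $u=i-\alpha$. This coefficient is
divisible by $(Y-1)^m$, so it contains powers $Y^j$ and $Y^{j'}$ with
$j\ge0$ and $j'\ge j+m$. Hence
$$
\theta\sigma(j+m)\le u\le b+\theta\sigma(1-\sigma)j .
$$
The first inequality gives $u\ge\theta\sigma m$. Eliminating $j$ between
the two gives $u\le b+(1-\sigma)(u-\theta\sigma m)$, that is,
$u\le b/\sigma-\theta(1-\sigma)m$. So the exponents of $G_1(z,1)$ lie in an
interval of length $b/\sigma-\theta m$, and this number bounds the order of
$G_1(z,1)$ at $z=1$. Therefore
$\nu_{(1,1),\theta}(G)\le\theta m+(b/\sigma-\theta m)=b/\sigma$.
\end{proof}

\begin{proof}[Proof of \ref{genus2}]
Fix rational numbers $\theta,\sigma\in(0,1)$. By Lemma \ref{closed} and
irreducibility, it is enough to construct one triple over $\bar K$ such
that
\begin{equation}
\label{goal}
\sigma\,\nu_{x,\theta}(D)\le\beta(D)+\frac{\theta\sigma^2}2\,n(D)
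\end{equation}
for all effective $D$. Indeed, removing from $D$ the copies of $F_x$ we
then get $\delta_x(D;\theta,\sigma)\le0$. Since $V$ may be twisted by a
line bundle, only the parity of $e$ matters.

Put $\theta_1=\theta\sigma$ and $\theta_2=\theta\sigma(1-\sigma)$, and
choose an integer $s>0$ such that $s\theta_1$ and $s\theta_2$ are integers.
Take a regular degeneration whose special fibre is a chain
$C_0,C_1,\dots,C_{2s}$, with $C_0$ and $C_{2s}$ elliptic and the other
components rational. Define
$$
h_v=\theta_1v\quad(v\le s),\qquad
h_v=\theta_1s+\theta_2(v-s)\quad(v\ge s).
$$
Let $r_0=2$, and let $r_{2s}\in\{2,3\}$ have the parity of $e$. For $v=0$
and for $v=2s$, choose $r_v$ points of $\cC_K$, rational over $K$, which
specialize to distinct points of $C_v$ other than the node. Over them take
the points of $\cC_K\times\PP^1$ with coordinates $y=lt^{h_v}$,
$l=1,\dots,r_v$. Let $X$ be the elementary transform of $\cC_K\times\PP^1$
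at these $r_0+r_{2s}$ points. Finally let $x=(c,t^{h_s})$, where $c$ is a
$K$-point specializing to $C_s$.

Let $D$ be an effective divisor on $X_{\bar K}$. Adjoining a root of $t$
and resolving gives a situation of the same kind, with a larger $s$, so we
may assume that $D$ is defined over $K$. It corresponds to a polynomial
$f=\sum_{j=0}^nf_jy^j$ whose coefficients are sections on $\cC_K$ of a line
bundle $A$. Extend $A$ to $\cC$, define $\varphi$ by \eqref{phi}, and put
$$
b_v=\deg A|_{C_v}-\Delta\varphi(v),\qquad\text{so that}\qquad
\sum_vb_v=\deg A .
$$
For $v\ne0,s,2s$ we have $\Delta h(v)=0$, so Lemma \ref{orders}, applied to
any active $j$, gives $b_v\ge0$.

For $v=0,s,2s$, substitute $y=t^{h_v}Y$ in $f$, divide by $t^{\varphi_v}$
and restrict to $C_v$. The result is $G_v=\sum\bar f_jY^j$, the sum being
over the $j$ active at $v$. By semicontinuity, $G_0$ and $G_{2s}$ have
multiplicity at least $n$ at $r_0$ and $r_{2s}$ points respectively, with
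coordinates $Y=1,\dots,r_v$. Hence for $v=0,2s$ the polynomial $G_v$
defines a divisor $D_v$ on the elementary transform $X_v$ of
$C_v\times\PP^1$ at these points. It is effective up to a multiple of the
fibre over the node $p_v$ of $C_v$, and
$\beta(D_v)=\deg A|_{C_v}-r_vn/2$ by \eqref{elm}.

The hypotheses of Lemma \ref{parabolic} hold on $X_v$ at the points
$(p_v,0)$ and $(p_v,\infty)$. Indeed, the graph of a map $C_v\to\PP^1$ of
degree $a$, passing through $l$ of the $r_v$ points, has self-intersection
$2a+r_v-2l$ on $X_v$. If $a>0$ then $a\ge2$, and this number is at least
$1$. If $a=0$ then $l\le1$, and $l=0$ for the constants $0$ and $\infty$.

By Lemma \ref{orders}, the coefficient of $Y^j$ in $G_0$ has order at least
$\Delta\varphi(0)-j\theta_1$ at $p_0$, and in $G_{2s}$ it has order at
least $\Delta\varphi(2s)+j\theta_2$ at $p_{2s}$. The equation of $D_{2s}$
at $Y=\infty$ is $\sum\bar f_j\,(1/Y)^{n-j}$. Therefore
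$$
\nu_{(p_0,0),\theta_1}(D_0)\ge\Delta\varphi(0),\qquad
\nu_{(p_{2s},\infty),\theta_2}(D_{2s})\ge\Delta\varphi(2s)+n\theta_2,
$$
and Lemma \ref{parabolic} yields
$$
b_0\ge\frac n2(r_0-\theta_1),\qquad b_{2s}\ge\frac n2(r_{2s}+\theta_2).
$$
As $\theta_1-\theta_2=\theta\sigma^2$, we conclude from \eqref{elm} that
\begin{equation}
\label{bs}
b_s\le\deg A-b_0-b_{2s}\le\beta(D)+\frac{\theta\sigma^2}2\,n .
\end{equation}

It remains to look at $G_s$. Choose the coordinate $z$ on $C_s$ which is
$0$ on $C_{s-1}$, $\infty$ on $C_{s+1}$, and $1$ at the specialization of
$c$. Trivializing $A|_{C_s}$ away from $\infty$, we may regard $G_s$ as an
element of $\C[z,z^{-1},Y]$. Put $\alpha=\varphi_{s-1}-\varphi_s$. Lemma
\ref{orders} at the two nodes says that its monomials $z^iY^j$ satisfy
$$
\theta_1j\le i-\alpha\le b_s+\theta_2j .
$$
By semicontinuity and Lemma \ref{triangle},
$\nu_{x,\theta}(D)\le\nu_{(1,1),\theta}(G_s)\le b_s/\sigma$. Together with
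\eqref{bs} this proves \eqref{goal}.
\end{proof}

\section{Good fibres in genus four}
\label{four}

Proposition \ref{move} gives no control over the coordinate $y_0$, so we
need tails on which a whole fibre is good. We obtain them by joining two
curves of genus $2$ in such a way that their bad points do not match.

\begin{Pro}
\label{genus4}
For every integer $e$ there are a smooth curve $C$ of genus $4$, a vector
bundle $V$ of rank two and degree $e$ on $C$, and a point $c\in C$ which is
good for $V$.
\end{Pro}
\begin{proof}
By Proposition \ref{genus2} we can choose, for $i=1,2$, a curve $T_i$ of
genus $2$, a bundle $V_i$ and a point $p_i\in T_i$, with $\deg V_1=e$ and
$\deg V_2=0$, such that the fibre of $\PP(V_i)$ over $p_i$ contains a good
point. By Lemma \ref{closed} the bad points of this fibre form a countable
set $\Sigma_i$. Attach $T_1$ and $T_2$ to $M=\PP^1$ at the $p_i$, and glue
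$V_1$ and $V_2$ to the trivial bundle on $M$. The two fibres are then
identified with $\PP^1$, and for a very general gluing
$\Sigma_1\cap\Sigma_2=\emptyset$.

Let $\cC_B\to B$ be the family of Lemma \ref{family}, with a section $c$
through a point of $M$ other than $p_1$ and $p_2$. After shrinking $B$, the
fibres of $\PP(V)$ over $c$ form a product $B\times\PP^1$, and the curves
over $B^\circ=\{t_1t_2\ne0\}$ are smooth. We claim that for no type
$\tau=(n,\beta,\theta,\sigma)$ the set of $\tau$-bad points of
$B^\circ\times\PP^1$ dominates $B$. A very general point of $B$ then gives
the required $C$, $V$ and $c$.

Suppose the contrary. Let $Z\subset B\times\PP^1$ be the closure of a
dominating component, and let $Z_0\ne\emptyset$ be its fibre over $0$.
Every point of $Z_0$ is the specialization of a $\tau$-bad point along an
arc, so $Z_0\subset\Sigma_1\cup\Sigma_2$ by Proposition \ref{move}.
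Therefore $Z_0$ is finite and $Z$ is a divisor. Pick $y_0\in Z_0$. By
symmetry we may assume $y_0\notin\Sigma_2$.

Let $\ell$ be a positive integer. The intersection of $Z$ with the surface
$\{t_1=t_2^\ell\}\times\PP^1$ contains a curve through $(0,y_0)$, and this
curve does not lie over $0$ because $Z_0$ is finite. It provides a
degeneration in which $p_1$ is $\ell$ times as thick as $p_2$, together
with a $\tau$-bad point $x$ specializing to $(c(0),y_0)$. Let $D$ be a
divisor showing that $x$ is $\tau$-bad. In Proposition \ref{move} we have
$\lambda_1=1/(\ell+1)$, and $x_2$ is good, so
$$
0<\delta_x(D;\theta,\sigma)\le\delta_{x_1}(D_1;\lambda_1\theta,\sigma).
$$
We may remove the copies of $F_{x_1}$ from $D_1$ without changing its
defect. After this $\beta(D_1)\ge0$, because $\PP(V_1)$ has a good point,
and by \eqref{trivial} the right hand side is at most $n/(\ell+1)$. But the
positive defects of type $\tau$ are bounded away from zero, so we have a
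contradiction for large $\ell$.
\end{proof}

\section{Global Seshadri constants need not be rational}
\label{all}

We are now ready to deal with all points at once.

\begin{Pro}
\label{main}
Let $g\ge12$ and $e$ be integers. If $(C,V)$ is a very general pair with
$C$ of genus $g$ and $V$ of rank two and degree $e$, then every point of
$\PP(V)$ is good.
\end{Pro}

Let $\fM$ be the stack of pairs $(C,V)$, where $C$ is a stable curve of
genus $g$ and $V$ is a vector bundle of rank two and degree $e$ on $C$.
Deformations of vector bundles on nodal curves are unobstructed, so $\fM$
is smooth over the stack of stable curves. Hence $\fM$ and its universal
curve $\cC_\fM$ are smooth, and the irreducible open substack $\fM^\circ$
where $C$ is smooth is dense. Arcs in these stacks are taken in smooth
charts.

Assume that Proposition \ref{main} is false. Then for some type $\tau$ the
$\tau$-bad points dominate $\fM^\circ$. Their image in the universal curve
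over $\fM^\circ$ is closed by Lemma \ref{closed}, and it contains an
irreducible divisor which dominates $\fM^\circ$. (If the image is the whole
curve, take a component of the divisor of Weierstrass points.) Let
$\cD\subset\cC_\fM$ be the closure of this divisor. It is an effective
Cartier divisor, of some degree $d>0$ on the fibres. Every geometric point
of $\cD$ lying on a smooth curve is the image of a bad point.

The contradiction will come from the following lemma.

\begin{Lem}
\label{misses}
Let $(C_0,V_0)\in\fM$ be as in Lemma \ref{family}, with $k\ge2$ tails.
Assume that each $p_i$ is good for $V_0|_{T_i}$. Then $\cD$ does not meet
$M$.
\end{Lem}
\begin{proof}
Let $\cC_B\to B$ be the family of Lemma \ref{family}. Shrink $B$ so that
the divisors $B_i=\{t_i=0\}$ are smooth and irreducible, and every node of
every fibre belongs to the section $q_i$ over some $B_i$ which extends
$p_i$. Suppose that an irreducible component $\Gamma$ of the preimage of
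$\cD$ in $\cC_B$ meets $M$. As $\cD$ is a Cartier divisor, $\Gamma$ has
codimension at most one.

If $\Gamma$ contains a point of a smooth fibre, then there is an arc in
$\Gamma$ whose generic point is on a smooth fibre and whose special point
is in $M$. Over the generic point of this arc there is a bad
$\bar K$-point, against Proposition \ref{move}.

So $\Gamma$ is a component of the preimage of some $B_i$. This preimage
consists of two irreducible families meeting along $q_i$. The first one,
$\cT$, is a deformation of $T_i$. The second one, $\cC'$, is a smoothing of
the union of $M$ and the other tails. Whichever of the two $\Gamma$ is, it
contains $q_i$.

Let $b\in B_i$ be very general. Then $q_i(b)$ is good for $V|_{\cT_b}$, by
Lemma \ref{closed} and the hypothesis on $p_i$. It is also good for
$V|_{\cC'_b}$. Indeed, otherwise the points of $\PP(V|_{\cC'})$ over $q_i$
which are $\tau'$-bad would dominate $B_i$ for some type $\tau'$. An arc in
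their closure with special point over $0$ would then contradict Proposition
\ref{move}, applied to $\cC'$ and its $k-1\ge1$ tails.

Now the node $q_i(b)$ of the curve $\cT_b\cup\cC'_b$ belongs to $\cD$. By
the definition of $\cD$, it is the special point of an arc in $\cD$ whose
generic point lies on a smooth curve. This arc gives a degeneration with
two tails $\cT_b$ and $\cC'_b$, and a bad $\bar K$-point which specializes
to a point over the node. The bundle is trivial near the node, as any
vector bundle is near a point. Since the node is good on both tails, this
contradicts Proposition \ref{move} once more.
\end{proof}

\begin{proof}[Proof of \ref{main}]
Let $e'$ be an integer. Consider the pairs $(C,V)\in\fM$ such that $C$
consists of two smooth components meeting at one point, of genera $4$ and
$g-4$, and $V$ has degree $e'$ on the first. They form an irreducible
family, so $\OO(\cD)$ has a constant degree $N(e')$ on the component of
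genus $4$. More generally, $\OO(\cD)$ has degree $N(e')$ on every smooth
tail of genus $4$ on which $V$ has degree $e'$, because the other nodes can
be smoothed keeping this one.

Let $k\in\{2,3\}$, and let $e_1,\dots,e_k$ be integers with sum $e$. By
Proposition \ref{genus4} there are curves $T_i$ of genus $4$, with bundles
of degrees $e_i$ and points $p_i$ which are good for them. Attach these
curves to a smooth curve $M$ of genus $g-4k\ge0$ carrying the trivial
bundle. The result is a point of $\fM$, and by Lemma \ref{misses} the
divisor $\cD$ does not meet $M$. So $\OO(\cD)$ has degree zero on $M$.
Moreover $\cD$ does not contain $T_i$, since it misses $p_i$. Hence
$$
N(e_1)+\dots+N(e_k)=d,\qquad N(e_i)\ge0 .
$$
The choices $(e,0)$ and $(e,0,0)$ give $N(0)=0$ and $N(e)=d$. The choice
$(e,e,-e)$ then gives $0\le N(-e)=-d$, which is absurd.
\end{proof}

\begin{Cor}
\label{formula}
Let $X=\PP(V)$ be as in Proposition \ref{main}, and let $x$ be any point of
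$X$.
\begin{enumerate}
\item For every ample line bundle $L$,
$$
\eps(L)=\eps(L,x)=\min\bigl(L\cdot F,\sqrt{L^2}\bigr).
$$
\item The only irreducible curves of negative self-intersection on the
blow-up of $X$ at $x$ are the exceptional curve and the strict transform of
$F_x$.
\end{enumerate}
\end{Cor}
\begin{proof}
The first claim follows from Lemma \ref{seshadri}. For the second, let
$D\subset X$ be an irreducible curve which is not a fibre, and put $n=n(D)$
and $m=\mult_xD\le n$. The inequality $\delta_x(D;1,m/n)\le0$ reads
$m^2\le2n\beta(D)=D^2$.
\end{proof}

\begin{Cor}
\label{irrational}
For every integer $d\ge3$ there are a smooth complex projective surface $X$
and an ample line bundle $L$ on $X$, with $L^2=d$, such that
$\eps(L,x)=\sqrt d$ for all $x\in X$. In particular, the global Seshadri
constant $\eps(L)=\sqrt d$ is irrational if $d$ is not a square.
\end{Cor}
\begin{proof}
Take $X$ as in Proposition \ref{main}, with $e\equiv d\pmod 2$. The
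tautological line bundle has class $\xi-\frac e2F$. So there is a line
bundle $L$ of class $d\xi+\frac12F$ if $d$ is odd, and of class
$\frac d2\xi+F$ if $d$ is even. In both cases $L$ is ample, $L^2=d$ and
$L\cdot F\ge\sqrt d$, and Corollary \ref{formula} applies.
\end{proof}

\begin{Rem}
The bound $g\ge12$ comes from the three tails of genus $4$ in the proof of
Proposition \ref{main}. The formula of Corollary \ref{formula} fails for
$g\le1$ (see \cite{Fue06}), and we do not know whether it holds for
$2\le g\le11$. Our argument does not cover the blow-ups of the plane
studied in \cite{FHHSS} and \cite{Jac26}, for which the existence of
irrational global Seshadri constants remains conditional.
\end{Rem}

\end{document}
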